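\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Undecidability of analytic hypoellipticity]
{A dynamical criterion for sums of squares and the undecidability of
analytic hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize analytic hypoellipticity by a dynamical condition for a class
of sums of squares of step two with a symplectic characteristic manifold. We
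deduce that the analytic hypoellipticity of H\"ormander operators is
undecidable and depends on Diophantine properties of the coefficients. Hence
no algebraic correction of Tr\`eves' conjecture can be true.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the operators
\begin{equation}\label{sos}
L=-\sum_j Y_j^2 ,
\end{equation}
where the $Y_j$ are finitely many real analytic vector fields satisfying the
bracket condition. They are $C^\infty$ hypoelliptic by H\"ormander's theorem
\cite{Ho1}. One calls $L$ \emph{analytic hypoelliptic} if every distribution
$U$ is analytic in any open set where $LU$ is analytic. Baouendi and Goulaouic
\cite{BG} showed that this can fail. Since then, the main problem has been to
find a condition on the $Y_j$ which plays in the analytic category the role of
the bracket condition.

Analytic hypoellipticity holds if the characteristic set is a symplectic
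manifold on which the symbol vanishes exactly to second order
\cite{Tr1,Ta,Me2,Sj}. Its failure is usually proved by solving a nonlinear
eigenvalue problem, as in the works of Christ \cite{Ch1},
Chanillo--Helffer--Laptev \cite{CHL} and Helffer--Robert--Wang \cite{HRW}. The
examples of \cite{HRW} were offered as evidence for the conjecture of Tr\`eves
\cite{Tr2}: $L$ should be analytic hypoelliptic if and only if all the Poisson
strata of its characteristic set are symplectic. Albano, Bove and Mughetti
\cite{ABM,BM1} proved that this condition is not sufficient, and called for a
revision of the conjecture. This left the problem of finding the correct
stratification, or some other condition of the same nature (see the survey
\cite{BM2}).

We show that there is no such condition. Let us say that $L$ is \emph{simple}
if the $Y_j$ have polynomial coefficients, the $Y_j$ and the $[Y_j,Y_k]$ span
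the tangent space everywhere, and $\Char L$ is a symplectic manifold. The
Poisson strata are then the components of $\Char L$. Let us say that $L$ is
\emph{singular at $0$} if $LU=0$ has a solution near $0$ which is not analytic
at $0$. This excludes analytic hypoellipticity, even in the sense of germs.

\begin{theorem}\label{thD}
With every $D\in\Z[\nu_1,\dots,\nu_k]$ one can associate explicitly a simple
operator $L_D$ on $\R^{6k+13}$, whose vector fields have coefficients in
$\Z[x]$, with the following property. If $D$ has finitely many zeros in
$\Z^k$, then $L_D$ is analytic hypoelliptic. Otherwise $L_D$ is singular at
$0$.
\end{theorem}

The construction gives more. Recall that $E\subset\N$ is a $\Sigma_2$ set if
$E=\{m:\ \exists a\ \forall b\ \ \mathcal R(m,a,b)\}$ for some decidable
relation $\mathcal R$ on $\N^3$.

\begin{theorem}\label{thE}
For every $\Sigma_2$ set $E$ there is a family of simple operators $L_m$,
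$m\in\N$, on a fixed space $\R^d$, with a fixed characteristic manifold and
vector fields with coefficients in $\Z[x,m]$, such that $L_m$ is analytic
hypoelliptic for $m\in E$ and singular at $0$ for $m\notin E$.
\end{theorem}

Taking for $E$ the halting set, and then its complement, we get:

\begin{corollary}\label{cor}
No algorithm decides whether a simple operator with integer coefficients is
analytic hypoelliptic. Moreover, neither the set of those which are analytic
hypoelliptic nor the set of those which are not is recursively enumerable.
\end{corollary}

The obstruction can also be seen, without any logic, on families depending on
a real parameter.

\begin{theorem}\label{thR}
There are two families of simple operators, each with a fixed characteristic
manifold, whose vector fields have coefficients in $\Z[x,\gamma]$ and are
affine in $\gamma\in\R$, with the following properties.

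{\rm (a)} In the first family, on $\R^9$, the operator is analytic
hypoelliptic if $\gamma=\Gamma(1/4)^4/(8\pi^2)$, and singular at $0$ for every
other $\gamma$.

{\rm (b)} In the second family, on $\R^{25}$, the operator is analytic
hypoelliptic for almost every $\gamma$ and for every irrational algebraic
$\gamma$. It is singular at $0$ if $\gamma$ is rational or a Liouville number.
\end{theorem}

\begin{remark}
In {\rm (b)} the good and the bad parameters are both dense. So analytic
hypoellipticity is not equivalent to any condition which defines a subanalytic
set of parameters in polynomial families. We return to this in Section
\ref{S5}.
\end{remark}

All these results come from a necessary and sufficient condition, Theorem
\ref{crit}. In its simplest case, one starts from a divergence free polynomial
vector field $v$ on $\R^n_q$ and a polynomial $g$, both vanishing at $0$, and
from an integer $M$. One builds a simple operator which is analytic
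hypoelliptic if and only if the approximate cohomological equation
\begin{equation}\label{cohom}
v\phi=g+O(|q|^{2M}),\qquad \nabla\phi=O(|q|^M),
\end{equation}
has a solution near $0$. The characteristic set lies over $q=0$ and does not
depend on $v$ and $g$. The solvability of \eqref{cohom}, on the other hand,
depends on the averages of $g$ along arbitrarily long orbits of $v$.

The sufficiency of \eqref{cohom} is proved by complex deformations (Section
\ref{S2}). For the necessity (Section \ref{S3}) we reduce, as in \cite{HRW},
to a quadratic pencil of operators. We do not look for an eigenvalue of the
pencil. We use subharmonicity to carry a resolvent estimate to large values of
the pencil parameter, where the maximum principle becomes available. In Section
\ref{S4} we construct a polynomial flow whose resonances are the integer zeros
of $D$.

\section{The deformation approach}\label{S2}

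We prove analyticity in one variable by showing that a deformed solution
depends holomorphically on the deformation parameter. This device is well
known for elliptic and parabolic equations (see for instance \cite{An}). It is
related to the complex deformations of Sj\"ostrand \cite{Sj}, and the contact
vector fields used in Section \ref{S3} play the role of Tartakoff's corrected
localizations \cite{Ta}.

Let $L$ be as in \eqref{sos}, with divergence free polynomial fields $Y_j$ on
$\R^d$. Let $y$ be one of the coordinates and $\eta$ its dual variable. Let
$\Omega$ be a convex open set such that
\begin{equation}\label{poinc}
\|U\|^2\le C\sum_j\|Y_jU\|^2,\qquad U\in C_0^\infty(\Omega).
\end{equation}
Norms without subscript are $L^2$ norms or operator norms on $L^2$. Let
$\mathcal H\subset L^2(\Omega)$ be the completion of $C_0^\infty(\Omega)$ for
the norm $(\sum\|Y_jU\|^2)^{1/2}$. It contains the Lipschitz functions with
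compact support. For $F\in L^2(\Omega)$, we denote by $GF$ the solution in
$\mathcal H$ of $LU=F$.

Let $T$ be a real, bounded, Lipschitz vector field on $\Omega$, and put
$\kappa_\eps(x)=x+\eps T(x)$. We call $T$ \emph{admissible} if
\begin{equation}\label{adm}
\kappa_\eps'(x)\,Y_j(x)=\sum_k b_{jk}(x,\eps)\,Y_k(\kappa_\eps(x))
\qquad\text{for almost every }x\in\Omega,
\end{equation}
where the matrix $b(\cdot,\eps)$ is holomorphic near $\eps=0$ with values in
$L^\infty(\Omega)$, is real for real $\eps$, and $b(\cdot,0)=I$.

\begin{lemma}\label{deform}
Let $T$ be admissible and equal to $\pa_y$ near $x^0\in\Omega$. Assume one of
the following conditions.
\begin{enumerate}
\item[(a)] $\kappa_\eps(\Omega)=\Omega$ for small real $\eps$, $U=GF$ with
$F\in L^2(\Omega)$, and $T=0$ wherever $F\ne0$.
\item[(b)] $\Omega$ is bounded, $LU=0$ near $\overline\Omega$, and every point
of $\pa\Omega$ has a neighborhood in which $U$ is analytic or in which $T=0$.
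\end{enumerate}
Then the part of $WF_a(U)$ over $x^0$ is contained in $\{\eta=0\}$.
\end{lemma}

\begin{proof}
Write $YU=(Y_jU)_j$ and
\[
a_\eps(\varphi,\psi)=\int_\Omega (b^{-1}Y\varphi)\cdot(b^{-1}Y\bar\psi)\,
\det\kappa'_\eps\,dx .
\]
For small $\eps$ this is a holomorphic family of bounded forms on
$\mathcal H$, and $a_0$ is the scalar product. Hence the solution
$\varphi_\eps\in\mathcal H$ of $a_\eps(\varphi_\eps,\cdot)=l_\eps$ is
holomorphic near $0$ whenever the antilinear form $l_\eps$ is.

For small real $\eps$, the map $\kappa_\eps$ is bi-Lipschitz onto an open set,
and \eqref{adm} gives $Y(U\circ\kappa_\eps)=b\,(YU)\circ\kappa_\eps$. Therefore
\[
a_\eps(U\circ\kappa_\eps,\psi)=\int_{\kappa_\eps(\Omega)}
YU\cdot Y(\bar\psi\circ\kappa_\eps^{-1})\,dx,
\qquad\psi\in C_0^\infty(\Omega).
\]
In case (a), composition with $\kappa_\eps$ preserves $\mathcal H$, and the
right hand side equals $(F,\psi\circ\kappa_\eps^{-1})=(F,\psi)$. So
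$U\circ\kappa_\eps$ extends holomorphically in $\eps$.

In case (b), $U$ is smooth and the right hand side is zero. Take
$\chi\in C_0^\infty(\Omega)$ such that the support of $1-\chi$ in
$\overline\Omega$ is covered by the neighborhoods of the hypothesis. Then
$(1-\chi)(U\circ\kappa_\eps)$ extends holomorphically in $\eps$, with values in
the Lipschitz functions. The function $\chi\,(U\circ\kappa_\eps)\in\mathcal H$
solves the problem with $l_\eps=-a_\eps((1-\chi)(U\circ\kappa_\eps),\cdot)$,
so it extends as well.

Near $x^0$, the map $\kappa_\eps$ is the translation $y\mapsto y+\eps$. In both
cases Cauchy's inequalities thus give $\|\pa_y^jU\|\le C^{j+1}j!$ in a
neighborhood of $x^0$. With the usual cutoff functions $\chi_j$ of
\cite[Section 8.4]{Ho2} we get $|\eta|^j|\widehat{\chi_jU}|\le C^{j+1}j^j$,
which is the conclusion.
\end{proof}

We shall combine this lemma with the inclusion
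$WF_a(U)\subset WF_a(LU)\cup\Char L$ \cite[Theorem 8.6.1]{Ho2}.

\section{The dynamical criterion}\label{S3}

Fix integers $n\ge2$ and $M\ge2$. Consider on $\R^n_q\times\R_t$ a finite
family of vector fields
\begin{equation}\label{Xi}
X_i=v_i+g_i(q)\,\pa_t ,
\end{equation}
where $v_i$ is a real divergence free polynomial vector field on $\R^n_q$,
$g_i$ is a real polynomial, and both vanish at $q=0$. We assume that the family
contains the \emph{auxiliary fields}
\begin{equation}\label{aux}
|q|^{2M}\pa_t,\qquad q_k^M\pa_{q_j},\qquad
(q_j+q_k)^M(\pa_{q_j}-\pa_{q_k})\qquad(j\ne k).
\end{equation}
These span the tangent space wherever $q\neq0$. On this set,
$|e|_X=\min\{|c|:\ e=\sum c_iX_i\}$ is therefore a Riemannian metric. For a
piecewise smooth curve $\mathcal C$ in $\{q\neq0\}$, we denote by
$\Delta t(\mathcal C)$ the increment of $t$ along $\mathcal C$, and we put
\[
\ell(\mathcal C)=\int |q|^{2M}\,|\dot{\mathcal C}(\theta)|_X\,d\theta .
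\]

We use on $\R^{2n+5}$ the coordinates $x=(Q,P,y)$, where $Q=(q,t,u)$ and
$P=(p,r,s)$ belong to $\R^n\times\R\times\R$. Put
\[
Z_j=\pa_{Q_j}-P_j\pa_y,\qquad R=|p|^2+|q|^{2M},
\]
and
\begin{equation}\label{L}
L=-\sum_{j=1}^{n+2}\bigl(\pa_{P_j}^2+Z_j^2\bigr)-(R\,\pa_y)^2
-\sum_i\Bigl(X_i^2+\bigl((s+2)X_i\bigr)^2\Bigr).
\end{equation}
All these fields are divergence free, and $[Z_j,\pa_{P_j}]=\pa_y$. The
characteristic set consists of the covectors
\begin{equation}\label{char}
\eta\,(dy+r\,dt+s\,du),\quad \eta\neq0,\qquad\text{over } \{q=p=0\}.
\end{equation}
It is symplectic, because $dy+r\,dt+s\,du$ is a contact form on $\{q=p=0\}$.
Thus $L$ is simple.

\begin{theorem}[The dynamical criterion]\label{crit}
The following properties are equivalent.
\begin{enumerate}
\item[(i)] $L$ is analytic hypoelliptic in $\R^{2n+5}$.
\item[(ii)] $L$ is not singular at $0$.
\item[(iii)] There are $C,\delta>0$ such that
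$|\Delta t(\mathcal C)|\le C\,\ell(\mathcal C)$ for every curve $\mathcal C$
whose projection on $\R^n_q$ is a closed curve in $\{0<|q|<\delta\}$.
\item[(iv)] There is a real locally Lipschitz function $\phi$ on a punctured
neighborhood of $0$ in $\R^n$ such that, almost everywhere and for all $i$,
\begin{equation}\label{coh}
|g_i-v_i\phi|\le C|q|^{2M}.
\end{equation}
\end{enumerate}
\end{theorem}

By homogeneity, the conditions \eqref{coh} for the auxiliary fields amount to
$|\nabla\phi|\le C|q|^M$. The implication (i)$\Rightarrow$(ii) is trivial. We
prove the three others in turn.

\subsection{Construction of $\phi$: (iii) implies (iv)}
Fix $q_*$ in the punctured ball. Let $\phi(q)$ be the infimum of
$\Delta t(\mathcal C)+C\ell(\mathcal C)$ over the curves whose projection joins
$q_*$ to $q$ in this set. Both $\Delta t$ and $\ell$ are invariant under
translations in $t$. Closing $\mathcal C$ by a fixed return path, we see from
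(iii) that $\phi(q)>-\infty$. If the projection of a curve $\mathcal C$ joins
$q$ to $q'$, concatenation with $\mathcal C$ and with its reverse gives
\[
|\Delta t(\mathcal C)-\phi(q')+\phi(q)|\le C\,\ell(\mathcal C).
\]
So $\phi$ is locally Lipschitz. Short integral curves of $X_i$ give
\eqref{coh} at the points where $\phi$ is differentiable. \qed

\begin{lemma}\label{reg}
If {\rm (iv)} holds, one can choose $\phi$ of class $C^{1,1}$ near $0$, with
$\phi(0)=0$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(\R^n)$ be real, even and of integral one. Put
$\epsilon(q)=|q|^M$ and
$\tilde\phi(q)=\int\phi(q+\epsilon(q)z)\chi(z)\,dz$ for small $q\ne0$. At the
points $q+\epsilon z$ we have $\nabla\phi=O(\epsilon)$. Since $v_i(0)=0$, we
have $v_i\epsilon=O(\epsilon)$, and so
$v_i(q)+(v_i\epsilon)z=v_i(q+\epsilon z)+O(\epsilon)$. Consequently
\begin{align*}
v_i\tilde\phi(q)&=\int (v_i\phi)(q+\epsilon z)\chi(z)\,dz+O(\epsilon^2)\\
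&=\int g_i(q+\epsilon z)\chi(z)\,dz+O(\epsilon^2)=g_i(q)+O(\epsilon^2),
\end{align*}
where the last step uses that $\chi$ is even. Next,
$\nabla\tilde\phi(q)=\int K(q,q')\nabla\phi(q')\,dq'$, with
$K=\epsilon^{-n}\chi(z)(I+\nabla\epsilon\otimes z)$ and $z=(q'-q)/\epsilon$.
As $\int|\nabla_qK|\,dq'=O(1/\epsilon)$, the second derivatives of
$\tilde\phi$ are bounded. Since $n\ge2$, the function $\tilde\phi$ extends to a
$C^{1,1}$ function near $0$. We subtract its value at $0$.
\end{proof}

\subsection{Analytic regularity: (iv) implies (i)}
Take $\phi$ as in Lemma \ref{reg}. Let $\delta>0$ be so small that $\phi$ is
defined and $|\phi|\le\delta/8$ on
$\Omega=\{x\in\R^{2n+5}:\ |q|_\infty<3\delta\}$. Inequality \eqref{poinc} holds
in $\Omega$, by integration by parts and $Z_1q_1=1$. Let
$H\in C_0^\infty(]-\delta/2,\delta/2[)$ be real and equal to $1$ on
$[-\delta/4,\delta/4]$.

Given a point $x^1$ with $q^1=p^1=0$, put $\chi=\prod_jH(q_j)H(p_j)$ and
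\begin{gather*}
h^1=\chi(q,p)\,H(r-r^1)H(s-s^1),\qquad h^2=H(u-u^1),\\
h^3=H(t-t^1-\phi(q))\,H(s-s^1).
\end{gather*}
Denoting derivatives by subscripts, we define
\begin{align*}
T_1&=(h^1-rh^1_r-sh^1_s)\,\pa_y+h^1_r\,\pa_t+h^1_s\,\pa_u,\\
T_2&=h^2\,\pa_y-h^2_u\,\pa_s,\\
T_3&=(h^3-sh^3_s)\,\pa_y+h^3_s\,\pa_u-h^3_q\cdot\pa_p-h^3_t\,\pa_r,\\
T_4&=H(y-y^1)\,\pa_y+H'(y-y^1)\,P\cdot\pa_P .
\end{align*}
The four fields are equal to $\pa_y$ near $x^1$.

\begin{lemma}\label{fields}
The fields $T_1,T_2,T_3$ are admissible in $\Omega$, and satisfy
$\kappa_\eps(\Omega)=\Omega$ for small real $\eps$. The field $T_4$ is
admissible in every bounded convex open subset of $\Omega$.
\end{lemma}

\begin{proof}
Write $T=T^Q\cdot\pa_Q+T^P\cdot\pa_P+T^y\pa_y$. In each case $T$ is bounded and
Lipschitz, $T^q=0$, and for each $j$ one of $T^{Q_j}$, $T^{P_j}$ vanishes
identically. For $T_1,T_2,T_3$, the map $\kappa_\eps$ is a small Lipschitz
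perturbation of the identity on each space $\{q=\text{const}\}$, hence a
bijection of it.

Let $S$ be one of $\pa_{P_j}$, $Z_j$, $X_i$, $\pa_y$. Then
$\kappa_\eps'S=S+\eps\,ST$, where $S$ acts on the components of $T$. The
coefficients of $S$ are the same at $x$ and at $\kappa_\eps(x)$, except that
$Z_j\circ\kappa_\eps=Z_j-\eps T^{P_j}\pa_y$. It follows that
\begin{equation}\label{push}
\kappa'_\eps S=S\circ\kappa_\eps+\eps\Bigl(ST^Q\cdot(Z\circ\kappa_\eps)
+ST^P\cdot\pa_P+\omega(S)\,\pa_y\Bigr),
\end{equation}
where $\omega(S)=ST^y+P\cdot ST^Q$, with the additional term $T^{P_j}$ when
$S=Z_j$. The functions $ST^Q$ and $ST^P$ are bounded. A direct computation
gives:
\begin{itemize}
\item for $T_1$, $\omega(S)=(S\chi)H(r-r^1)H(s-s^1)$, which is bounded and
vanishes for $|(q,p)|_\infty<\delta/4$;
\item for $T_2$, $\omega(S)=0$ for all $S$;
\item for $T_3$, $\omega(X_i)=h^3_t\,(g_i-v_i\phi)$, and $\omega(S)=0$
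otherwise;
\item for $T_4$, $\omega(\pa_y)=H'(y-y^1)$, and $\omega(S)=0$ otherwise.
\end{itemize}
So $|\omega(S)|\le CR$ for $S\ne\pa_y$. This is where \eqref{coh} is used.
Moreover $|T^p|\le CR^{1/2}$, because $|\nabla\phi|\le C|q|^M$. Hence
$(R\circ\kappa_\eps)/R$ is a polynomial in $\eps$ with bounded coefficients and
constant term $1$. Therefore $\omega(S)\pa_y$ is a multiple of
$(R\,\pa_y)\circ\kappa_\eps$, with a bounded coefficient holomorphic in
$\eps$. This proves \eqref{adm} for $\pa_{P_j}$, $Z_j$ and $X_i$.

For the field $R\,\pa_y$, multiply \eqref{push} by $R$, and note that
$\pa_yT=0$ except for $T_4$, where the domain is bounded. For the field
$(s+2)X_i$, multiply \eqref{push} by $s+2$. The variable $s$ is bounded on the
support of $X_iT$, and $s+2=(s+2)\circ\kappa_\eps-\eps T^s$ with $T^s$ bounded.
So \eqref{adm} holds for this field too.
\end{proof}

Denote by $\pi$ the projection $x\mapsto(Q,P)$.

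\begin{lemma}\label{horiz}
Let $x^1\in\Omega$, and let $F\in L^2(\Omega)$ vanish on
$\{|\pi x-\pi x^1|_\infty<\delta\}$. Then $GF$ is analytic near $x^1$.
\end{lemma}

\begin{proof}
If $(q^1,p^1)\ne0$, then $L$ is elliptic at $x^1$. Otherwise write
$F=F_1+F_2+F_3$, where the three terms are supported respectively in
\[
|(q,p,r-r^1,s-s^1)|_\infty\ge\delta,\qquad |u-u^1|\ge\delta,\qquad
|t-t^1|\ge\delta .
\]
Then $T_j=0$ on the support of $F_j$. By Lemma \ref{deform}(a), the part of
$WF_a(GF_j)$ over $x^1$ lies in $\{\eta=0\}$. It also lies in $\Char L$, so it
is empty by \eqref{char}.
\end{proof}

Now let $LU$ be analytic near $x^0$. By ellipticity we may assume that
$q^0=p^0=0$. The function $U$ is smooth near $x^0$. Since $dp_1$ is not
characteristic, the Cauchy--Kowalevski theorem allows us to assume that $LU=0$
for $|x-x^0|_\infty<3\delta$, after decreasing $\delta$. Take a smooth cutoff
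function $\chi_0$ with compact support in this cube, equal to $1$ for
$|x-x^0|_\infty\le\delta$. Then $\chi_0U=GF$ with $F=L(\chi_0U)$. Write
$F=F'+F''$, where $F''$ is the restriction of $F$ to
$\{|\pi x-\pi x^0|_\infty<\delta\}$, extended by zero.

By Lemma \ref{horiz}, $GF'$ is analytic near $x^0$. The function $F''$ is
supported in $|y-y^0|\ge\delta$. So $L(GF'')=0$ near the closure of
\[
\Omega'=\{|\pi x-\pi x^0|_\infty<2\delta,\ |y-y^0|<\delta/2\}.
\]
By Lemma \ref{horiz} again, $GF''$ is analytic near the points of $\pa\Omega'$
where $|\pi x-\pi x^0|_\infty=2\delta$. Near the other boundary points, the
field $T_4$ centered at $x^0$ vanishes. Lemma \ref{deform}(b) and \eqref{char}
show that $GF''$ is analytic near $x^0$. Hence so is $U$. \qed

\subsection{A quadratic pencil: (ii) implies (iii)}
For $\lambda\geq1$ and $\beta\in\R$, consider the functions
\begin{equation}\label{ansatz}
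U=e^{i\lambda(y+\beta u)}\varphi(q,t,p,r,\sigma),\qquad\sigma=s-\beta .
\end{equation}
With $\mu=1+\beta$, the operator $L$ acts on $\varphi$ by
\begin{align*}
L(\lambda,\mu)={}&-\Delta_{p,r,\sigma}+|D_q-\lambda p|^2+(D_t-\lambda r)^2
+\lambda^2(\sigma^2+R^2)\\
&-\bigl(1+(\mu+1+\sigma)^2\bigr)\sum_iX_i^2 ,
\end{align*}
where $D_q=-i\pa_q$ and $D_t=-i\pa_t$. Let $B_\delta$ and $K_\delta$ be the
open cubes of center $0$ and half side $\delta$, in the variables
$(q,t,p,r,\sigma)$ and $(q,t)$ respectively. We consider $L(\lambda,\mu)$ on
$B_1$ with the Dirichlet condition, for complex $\mu$ with $\re\mu>0$. Since
$1+\sigma>0$,
\[
\re\frac{1+(\mu+1+\sigma)^2}{\mu}
=\bigl(1+(1+\sigma)^2\bigr)\re\frac1\mu+2(1+\sigma)+\re\mu>0 .
\]
So the form of $\mu^{-1}L(\lambda,\mu)$ is coercive on $H^1_0(B_1)$, and its
real part is at least $\re(1/\mu)\lambda^2\|\sigma\varphi\|^2$. Thus
$L(\lambda,\mu)^{-1}$ exists, is holomorphic in $\mu$, and satisfies
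\begin{equation}\label{accr}
\|\lambda^2\sigma L(\lambda,\mu)^{-1}\sigma\|\le |\mu|/\re\mu .
\end{equation}
For real $\mu$ we also have $L(\lambda,\mu)\ge-\pa_\sigma^2\ge1$. We assume
(ii) from now on.

\begin{lemma}\label{subh}
There are $\delta,c>0$ such that the operators
\[
\mathcal T_\lambda(\tau)=\lambda^2\,1_{B_\delta}\,\sigma\,
L(\lambda,\lambda/\tau)^{-1}\sigma\,1_{\{|t|>1/4\}}
\]
satisfy
$\limsup_{\lambda\to\infty}\|\mathcal T_\lambda(\tau)\|\le\tau e^{-c(\tau-1)}$
for every $\tau>1$.
\end{lemma}

\begin{proof}
We begin with a classical category argument. Let $\mathcal N$ be the Hilbert
space of the $L^2$ solutions of $LU=0$ in $\{|x|_\infty<1/4\}$. By (ii), it is
the union over $l\ge4$ of the closed, convex, symmetric sets
\[
\{U:\ \|\pa_y^jU\|_{L^2(|x|_\infty<1/l)}\le l^{j+1}j!\ \text{ for all }j\}.
\]
By Baire's theorem there are $\delta\in\,]0,1/8]$ and $C$ such that
$\|\pa_y^jU\|_{L^2(|x|_\infty<2\delta)}\le C^{j+1}j!\,\|U\|$ on $\mathcal N$.
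Apply this to \eqref{ansatz} and optimize in $j$. If $\mu$ is real,
$|\mu-1|\le\delta$, and $L(\lambda,\mu)\varphi=0$ for $|t|<1/4$, we get
$\|\varphi\|_{L^2(B_\delta)}\le Ce^{-2c_0\lambda}\|\varphi\|$ with $c_0>0$.
Hence $\|\mathcal T_\lambda(\tau)\|\le e^{-c_0\lambda}$ when $\lambda$ is large
and $\lambda/\tau\in[1-\delta,1]$.

Put $\tau=1+\lambda\zeta$. The function
$\log\|\tau^{-1}\mathcal T_\lambda(\tau)\|$ is subharmonic in $\re\zeta>0$. It
is nonpositive by \eqref{accr}. For large $\lambda$, it is at most
$-c_0\lambda$ on the segment $I=[1,1+\delta/2]$. By the two constants theorem
it is at most $-c_0\lambda\,\mathfrak h(\zeta)$, where $\mathfrak h$ is the
harmonic measure of $I$ in $\{\re\zeta>0\}\setminus I$. Hopf's lemma gives
$\mathfrak h(\zeta)\ge c_1\zeta$ for small $\zeta>0$, with $c_1>0$. It remains
to take $\zeta=(\tau-1)/\lambda$.
\end{proof}

In the limit $\lambda\to\infty$ we obtain a real operator, in which $1/\tau$ is
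a semiclassical parameter. For $0<\sigma_0<\delta$, let
\[
A_\tau=-\tau^{-2}\sum_iX_i^2+V,\qquad V=\sigma_0^2+|q|^{4M},
\]
be defined as the Friedrichs extension from $C_0^\infty(K_1)$.

\begin{lemma}\label{limit}
If $\tau>1$ and $\psi\in L^2(K_1)$ vanishes for $|t|\le1/4$, then
\[
\|A_\tau^{-1}\psi\|_{L^2(K_\delta)}\le\sigma_0^{-2}\,\tau e^{-c(\tau-1)}
\|\psi\| .
\]
\end{lemma}

\begin{proof}
Put $\mathcal L_\lambda=\lambda^{-2}L(\lambda,\lambda/\tau)$. As
$\mathcal L_\lambda\ge\sigma^2-\tau^{-2}\sum X_i^2$ in the sense of forms,
\begin{equation}\label{unif}
\|\sigma\mathcal L_\lambda^{-1}\sigma\|\le1,\qquad
\|\sigma\mathcal L_\lambda^{-1}X_i\|\le\tau .
\end{equation}
For fixed $\varphi\in C_0^\infty(B_1)$ we have in $L^2$, as
$\lambda\to\infty$,
\[
\mathcal L_\lambda\varphi\longrightarrow
\Bigl(-\tau^{-2}\sum X_i^2+|p|^2+r^2+\sigma^2+R^2\Bigr)\varphi .
\]
At $(p,r,\sigma)=(0,0,\sigma_0)$ this potential equals $V$.

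Let $f=A_\tau^{-1}\psi$. Choose $f_j\in C_0^\infty(K_1)$ with $f_j\to f$ and
$X_if_j\to X_if$ in $L^2$. Choose $\chi_j(p,r,\sigma)\in C_0^\infty$ of norm
one, with supports shrinking to $(0,0,\sigma_0)$. If $\lambda_j\to\infty$ fast
enough, then
\[
\mathcal L_{\lambda_j}(f_j\chi_j)=\psi\chi_j+\sigma E_j
-\tau^{-2}\sum_iX_i\bigl((X_if_j-X_if)\chi_j\bigr),\qquad\|E_j\|\to0 .
\]
Apply $1_{B_\delta}\sigma\mathcal L_{\lambda_j}^{-1}$. The norm of the left
hand side tends to $\sigma_0\|f\|_{L^2(K_\delta)}$. The first term on the right
becomes $\mathcal T_{\lambda_j}(\tau)(\psi\chi_j/\sigma)$, and the others tend
to zero by \eqref{unif}. We conclude by Lemma \ref{subh}.
\end{proof}

The last step is a lower bound for positive solutions in terms of the Agmon
distance, of the kind known for Schr\"odinger operators \cite{CS}.

\begin{lemma}\label{agmon}
Every curve $\mathcal C$ in $K_1\cap\{q\ne0\}$ which starts in $K_\delta$ and
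ends in $\{|t|>1/4\}$ satisfies $\ell(\mathcal C)\ge c/2$.
\end{lemma}

\begin{proof}
By approximation we may assume that $\mathcal C$ is a smooth embedded arc. Let
$\ell_0=\int V^{1/2}|\dot{\mathcal C}|_X$. Take a thin tube around
$\mathcal C$ in $K_1\cap\{q\neq0\}$, with coordinates
$(\theta,z)\in[0,\ell_0]\times\{|z|\le1\}$. We require that
$\mathcal C=\{z=0\}$ and that $V^{1/2}|\pa_\theta|_X$ be equal to $1$ on
$\mathcal C$ and at most $3/2$ in the tube. The function
$\Phi=2\theta-2\ell_0|z|^2$ satisfies
\[
\sum_i(X_i\Phi)^2\ge(\pa_\theta\Phi)^2/|\pa_\theta|_X^2\ge\tfrac{16}{9}V .
\]
Hence $A_\tau(e^{\tau\Phi}-1)\le0$ in the tube for large $\tau$.

Let $\chi(\theta)\ge0$ be smooth, with $\chi(\ell_0)=0$, and equal to $1$
outside a short final interval over which the tube lies in $\{|t|>1/4\}$. Let
$\psi\in C_0^\infty(K_1\cap\{|t|>1/4\})$ be nonnegative and equal to $1$ on
that part of the tube. The function $f_-=\chi\,(e^{\tau\Phi}-1)$ is nonpositive
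on the boundary of the tube, and $A_\tau f_-\le Ce^{2\ell_0\tau}\psi$ inside,
with $C$ independent of $\tau$.

The function $A_\tau^{-1}\psi$ is nonnegative, as one sees by testing its
equation against its negative part. It is smooth in the tube, where $A_\tau$ is
elliptic. The maximum principle gives
$f_-\le Ce^{2\ell_0\tau}A_\tau^{-1}\psi$ in the tube. For large $\tau$ we have
$f_-\ge1$ on a fixed nonempty open subset of $K_\delta$. By Lemma \ref{limit}
this forces $2\ell_0\ge c$. Finally, $\ell_0\to\ell(\mathcal C)$ as
$\sigma_0\to0$, and $c$ does not depend on $\sigma_0$.
\end{proof}

Let the projection of $\mathcal C$ be a closed curve in $\{0<|q|<\delta\}$.
Concatenate $j$ translates of $\mathcal C$, and cut the resulting curve each
time that $t$ has moved by $1/2$ from its value at the previous cut. We get at
least $2j|\Delta t(\mathcal C)|-1$ complete pieces. After a translation in $t$,
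Lemma \ref{agmon} applies to each of them. Letting $j\to\infty$, we obtain
$\ell(\mathcal C)\ge c\,|\Delta t(\mathcal C)|$. This is (iii), and Theorem
\ref{crit} is proved. \qed

\section{An application of the dynamical criterion: the arithmetic criterion}
\label{S4}

In this section the family \eqref{Xi} consists of the auxiliary fields and of
one more field $X=v+g\,\pa_t$. Condition (iv) is then \eqref{cohom}.

\subsection{A period}
We first prove Theorem \ref{thR}(a). Take $n=2$, $M=5$, $H=q_1^4+q_2^4$ and
\[
v=q_1^3\,\pa_{q_2}-q_2^3\,\pa_{q_1},\qquad
g=H\,(q_1^4-\gamma\,q_1^2q_2^2).
\]
The nontrivial orbits of $v$ are the closed curves $H=\varrho^4$. Let
$I(\gamma)$ be the integral of $g$ over one period of the orbit $H=1$. If
$\theta$ is the time along the orbits, the area element is
$\frac14\,dH\,d\theta$. So $I(\gamma)$ is a positive multiple of
\[
\int_{\R^2}(q_1^4-\gamma q_1^2q_2^2)e^{-H}dq
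=\tfrac14\Bigl(\Gamma(\tfrac54)\Gamma(\tfrac14)
-\gamma\,\Gamma(\tfrac34)^2\Bigr),
\]
which vanishes exactly for $\gamma=\Gamma(1/4)^4/(8\pi^2)$.

If $I(\gamma)=0$, solve $v\phi=g$ on $H=1$ and extend $\phi$ as a homogeneous
function of degree $6$. This gives \eqref{cohom}. If $I(\gamma)\neq0$, the
integral curve of $X$ over one period of $H=\varrho^4$ has
$\Delta t=I(\gamma)\varrho^6$ and $\ell=O(\varrho^8)$. So (iii) fails. \qed

\subsection{The arithmetic criterion}
Let $D$ and $\Pi$ be real polynomials on $\R^k$, of degree at most $e$, where
$e\ge1$. Put
\[
N=e+2+k+(2k+1)(k+e),\qquad N'=N+e,\qquad M=2(2N'+e+2).
\]
We take $n=3k+4$ and
$q=(w,z_0,z_1,\dots,z_k,a)\in\C^{k+2}\times\R^k$. We write $\rho=|w|^2$ and,
when $w\ne0$, $\alpha=a/\rho$. Let $v_0$ be the vector field on $\{w\neq0\}$
defined by the system
\begin{equation}\label{flow}
\begin{gathered}
\dot w=iw,\qquad\dot a=0,\qquad
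\dot z_j=i\rho^{-N}\re(w^j)\,z_j\quad(1\le j\le k),\\
\dot z_0=\frac i2\,\rho^{-N}\Bigl(D(\alpha)
+\sum_{j=1}^k(\rho^{-1}\re z_j-\alpha_j)\re(w^j)\Bigr)z_0 .
\end{gathered}
\end{equation}
We set
\begin{equation}\label{vg}
v=2\rho^{N'}v_0,\qquad g=\rho^{M-1}\,\Pi(\alpha)\,\re(z_0^2).
\end{equation}
Both are polynomial and vanish at $0$. Their coefficients are affine functions,
with integer coefficients, of those of $D$ and $\Pi$. Each complex coordinate
rotates at a speed which does not depend on its own argument, so $v$ is
divergence free. We denote by $L_{D,\Pi}$ the corresponding operator \eqref{L}
on $\R^{6k+13}$.

For $\nu\in\Z^k$ and $A>0$, put
\[
W(\nu)=|\Pi(\nu)|\prod_{j=1}^k(1+|\nu_j|)^{-1/3},\qquad
\mathcal Z_A=\{\nu\in\Z^k:\ |D(\nu)|\le(2+|\nu|)^{-A}\}.
\]

\begin{proposition}[The arithmetic criterion]\label{arith}
{\rm (a)} If $W$ is bounded on $\mathcal Z_2$, then $L_{D,\Pi}$ is analytic
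hypoelliptic.

{\rm (b)} If $W$ is unbounded on $\mathcal Z_A$ for $A=2N+2M+1$, then
$L_{D,\Pi}$ is singular at $0$.
\end{proposition}

If $D$ has integer coefficients, every $\mathcal Z_A$ is the set of its integer
zeros, and the two cases are complementary.

We use the following facts on the Bessel functions $J_l$, $l\in\Z$, of a real
variable $x$:
\begin{gather}
e^{ix\sin\vartheta}=\sum_lJ_l(x)e^{il\vartheta},\qquad
\sum_l|J_l(x)|\le C(1+|x|),\label{B1}\\
\sup_x|J_l(x)|\le C(1+|l|)^{-1/3},\qquad
|J_l(|l|)|\ge C^{-1}(1+|l|)^{-1/3}.\label{B2}
\end{gather}
The inequality in \eqref{B1} follows from Parseval's formula and the
Cauchy--Schwarz inequality. For the first bound in \eqref{B2}, see \cite{La}.
The second follows from $J_l(l)>0$ for $l\ge0$ and from Cauchy's asymptotic
formula for $J_l(l)$ \cite[\S8.2]{Wa}.

\begin{lemma}\label{vdc}
Let $\Psi$ be a real function whose derivative is a trigonometric polynomial of
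degree at most $k$, having a Fourier coefficient of modulus at least
$\Lambda\geq1$. Then the integral of $e^{i\Psi}$ over any interval of length
$2\pi$ has modulus at most $C_k\Lambda^{-1/(2k+1)}$.
\end{lemma}

\begin{proof}
A nonzero trigonometric polynomial of degree at most $k$ has no zero of order
$2k+1$. By compactness, $\max_{1\le l\le2k+1}|\Psi^{(l)}|\ge c_k\Lambda$
everywhere. Cut the interval into a bounded number of pieces, on each of which
$\Psi'$ is monotone and the maximum is attained by a fixed $l$. Van der
Corput's lemma \cite[Chapter VIII, Proposition 2]{St} bounds the integral over
such a piece by $C\Lambda^{-1/l}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arith}]
We work in $\{|q|<1,\ w\ne0\}$. The functions $\rho$, $\alpha$, $|z_j|$ and
$|q|$ are first integrals of \eqref{flow}. The orbit $q(\theta)$ starting at
$q$ is given by $w(\theta)=e^{i\theta}w$ and
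\begin{gather*}
z_j(\theta)=e^{i\vartheta_j(\theta)}z_j,\qquad
\vartheta_j(\theta)=\rho^{-N}\int_0^\theta\re(w^je^{ij\theta'})\,d\theta',
\qquad z_0(\theta)^2=e^{i\Theta(\theta)}z_0^2,\\
\Theta(\theta)=\rho^{-N}D(\alpha)\theta
+\sum_{j=1}^k\Bigl(\rho^{-1}\im\bigl(z_j(\theta)-z_j\bigr)
-\alpha_j\vartheta_j(\theta)\Bigr).
\end{gather*}
Expanding each $\exp(i\rho^{-1}\im z_j(\theta))$ by \eqref{B1}, we find
\begin{equation}\label{series}
g(q(\theta))=\rho^{M-1}\Pi(\alpha)\,
\re\sum_{\nu\in\Z^k}z_0^2\,c_\nu\,e^{i\Psi_\nu(\theta)}.
\end{equation}
Here $c_\nu$ depends neither on $\theta$ nor on $z_0$, $\Psi_\nu(0)=0$, and
\begin{gather*}
|c_\nu|=\prod_j|J_{\nu_j}(|z_j|/\rho)|,\qquad
\sum_\nu|c_\nu|\le C\rho^{-k},\\
\Psi_\nu'(\theta)=\rho^{-N}\Bigl(D(\alpha)
+\sum_j(\nu_j-\alpha_j)\re(w^je^{ij\theta})\Bigr).
\end{gather*}

We call $\nu$ \emph{resonant} if $|D(\alpha)|<\rho^{e+2}$ and
$|\nu-\alpha|<\rho^{e+2}$. If $\nu$ is not resonant, $\Psi'_\nu$ has a Fourier
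coefficient of modulus at least $C^{-1}\rho^{e+2+k-N}$. By Lemma \ref{vdc} and
the choice of $N$, the mean of $e^{i\Psi_\nu}$ over any interval of length
$2\pi$ is then $O(\rho^{k+e})$, uniformly in $\nu$. Also
$\Pi(\alpha)=O(\rho^{-e})$. So the total contribution of the nonresonant terms
to the mean of \eqref{series} over such an interval is
\begin{equation}\label{nonres}
O(\rho^{M-1}|z_0|^2)=O(|q|^{2M}).
\end{equation}

\emph{Proof of} (a). Let $q$ be small. There is at most one resonant $\nu$. If
there is one, then $|\nu|\le2/\rho$, and the gradients of $D$ and $\Pi$ are
$O(\rho^{1-e})$ between $\alpha$ and $\nu$. Hence
\[
|D(\nu)|\le C\rho^3\le(2+|\nu|)^{-2},\qquad |\Pi(\alpha)-\Pi(\nu)|\le C .
\]
Thus $\nu\in\mathcal Z_2$, and \eqref{B2} gives
$|\Pi(\alpha)c_\nu|\le C(W(\nu)+1)\le C'$. Together with \eqref{nonres}, this
shows that the mean $\bar g(q)$ of $g(q(\theta))$ over $[0,2\pi]$ is
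$O(|q|^{2M})$. Put
\[
\phi(q)=-\frac1{4\pi\rho^{N'}}\int_0^{2\pi}(2\pi-\theta)\,g(q(\theta))\,
d\theta .
\]
An integration by parts gives $v\phi=g-\bar g$.

The functions $\rho^{N'}\rho^{-N}D(\alpha)$, $\rho^N\vartheta_j$,
$\rho\alpha_j$ and $\rho^e\Pi(\alpha)$ are polynomials in $q$, with
coefficients bounded in $\theta$. It follows that
$\nabla_q\Theta=O(\rho^{-N'-1})$ for $0\le\theta\le2\pi$, and that
\[
|\phi|+|\nabla\phi|\le C\rho^{M-2N'-e-2}=C\rho^{M/2}\le C|q|^M .
\]
So $\phi$, extended by zero to $\{w=0\}$, is of class $C^1$ and satisfies
\eqref{cohom}. Theorem \ref{crit} gives (a).

\emph{Proof of} (b). Suppose that $L_{D,\Pi}$ is not singular at $0$. By
Theorem \ref{crit} and Lemma \ref{reg}, \eqref{cohom} has a bounded $C^1$
solution $\phi$ near $0$. Let $\nu\in\mathcal Z_A$ be large. Choose the initial
point
\[
\rho=|\nu|^{-2},\quad w=\sqrt\rho,\quad a=\rho\nu,\quad
z_j=\rho|\nu_j|\ \ (1\le j\le k),\quad |z_0|^2=\rho,
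\]
with the argument of $z_0$ such that $\Pi(\nu)z_0^2c_\nu\ge0$. Then
$\alpha=\nu$ and $|q|^2=4\rho$. We average over
$0\le\theta\le2\pi\rho^{-M}$. Note that $\rho^{-M}$ is an integer.

On this interval,
$|\Psi_\nu(\theta)|=\rho^{-N}|D(\nu)|\theta\le2\pi/|\nu|\le\pi/3$. All the
other indices are nonresonant. By \eqref{series}, \eqref{B2} and
\eqref{nonres}, the mean of $g(q(\theta))$ is at least
$\rho^M(C^{-1}W(\nu)-C)$. On the other hand,
\[
g(q(\theta))=2\rho^{N'}\frac d{d\theta}\phi(q(\theta))+O(\rho^M),
\]
so this mean is $O(\rho^M)$. The constants do not depend on $\nu$. Therefore
$W$ is bounded on $\mathcal Z_A$.
\end{proof}

\subsection{Some consequences}

\begin{proof}[Proof of Theorem \ref{thD}]
Take $\Pi=(1+|\nu|^2)^k$ and $L_D=L_{D,\Pi}$. Then $W(\nu)\to\infty$ as
$|\nu|\to\infty$. So $W$ is bounded on the integer zeros of $D$ if and only if
they are finite in number.
\end{proof}

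\begin{proof}[Proof of Theorem \ref{thR}{\rm (b)}]
Take $k=e=2$, $D=\nu_1-\gamma\nu_2$ and $\Pi=1+|\nu|^2$. Again $W$ tends to
infinity. The set $\mathcal Z_2$ is finite for almost every $\gamma$, by the
Borel--Cantelli lemma. It is finite for irrational algebraic $\gamma$, by
Roth's theorem. If $\gamma$ is rational or a Liouville number, every
$\mathcal Z_A$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thE}]
Let $E=\{m:\exists a\,\forall b\ \mathcal R(m,a,b)\}$. Let $S_m$ be the set of
$j\in\N$ such that, for every $a\le j$, the relation $\mathcal R(m,a,b)$ fails
for some $b$. Then $S_m$ is finite if and only if $m\in E$, and the set
$\{(m,j):j\in S_m\}$ is recursively enumerable.

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, every
recursively enumerable set is Diophantine. With the four squares theorem, this
gives $D_0\in\Z[m,\nu_1,\dots,\nu_l]$ such that, for $m\in\N$, $S_m$ is the set
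of first coordinates of the zeros of $D_0(m,\cdot)$ in $\Z^l$. Take $k=6l$,
write $\nu=(\nu^{(1)},\dots,\nu^{(6)})$ with $\nu^{(i)}\in\Z^l$, and put
\[
D=D_0(m,\nu^{(1)})^2+\sum_{i=2}^6|\nu^{(i)}-\nu^{(1)}|^2,\qquad
\Pi=\nu^{(1)}_1\prod_{j=1}^l\bigl(1+(\nu^{(1)}_j)^2\bigr).
\]
We can choose $e$ independent of $m$. On the integer zeros of $D$ we have
$2^{-l}|\nu_1^{(1)}|\le W(\nu)\le|\nu_1^{(1)}|$. So $W$ is bounded on them if
and only if $m\in E$. Proposition \ref{arith} applies to $L_m=L_{D,\Pi}$.
\end{proof}

\section{Comparison with earlier results}\label{S5}

\subsection{Stratifications}
The closest earlier examples are those of Albano, Bove and Mughetti \cite{ABM}:
\[
D_1^2+D_2^2+x_1^{2(r-1)}(D_3^2+D_4^2)+x_2^{2(p-1)}D_3^2+x_2^{2(q-1)}D_4^2,
\qquad 1<r<p<q .
\]
They have a single symplectic stratum and are not analytic hypoelliptic. The
failure is governed by an inequality between two orders of vanishing, which a
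finer stratification could hope to record. In our class the analogous case is
$v=0$, where \eqref{cohom} says that $g$ vanishes to order at least $2M$.

When $v\neq0$ the situation is different. The critical value in Theorem
\ref{thR}(a) is transcendental, since $\pi$ and $\Gamma(1/4)$ are algebraically
independent \cite{Chu}. So already in dimension $9$ no semialgebraic condition
defined over $\mathbb Q$ is correct. Theorem \ref{thR}(b) excludes all
subanalytic conditions. Finally, consider any algorithm which computes, from
vector fields with integer coefficients, a finite partition of $\Char L$ into
semialgebraic submanifolds defined over $\mathbb Q$. Whether all of them are
symplectic can be decided by the Tarski--Seidenberg theorem. By Corollary
\ref{cor}, this property is not equivalent to analytic hypoellipticity.

Diophantine conditions are familiar for \emph{global} hypoellipticity on tori
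since the work of Greenfield and Wallach \cite{GW}. Here they govern a local
property of subelliptic operators. The reason is that the flow \eqref{flow} has
invariant tori in every neighborhood of the origin.

\subsection{Nonlinear eigenvalues and Christ's metric}
In \cite{CHL,HRW} the failure of analytic hypoellipticity is deduced from the
nonvanishing of a trace, or of a coefficient of its semiclassical expansion.
Corollary \ref{cor} shows that no recursively enumerable list of such tests,
each verifiable by a finite computation, detects all the failures. The same
holds for sufficient conditions.

Analytic dependence on a parameter was used by Christ \cite{Ch2}, and in the
last remark of \cite{HRW}, to obtain the failure for generic values of that
parameter. Lemma \ref{subh} is inspired by this idea. In \eqref{L} the
parameter is carried by the coordinate $s$, through the factor $s+2$. This is
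why Theorem \ref{crit} has no exceptional values.

Christ \cite{Ch3} has proposed to relate analytic hypoellipticity to the
behavior of a metric on the cotangent bundle attached to the vector fields.
Conditions (iii) and (iv) are in this spirit, and a criterion of that kind is
compatible with Corollary \ref{cor}. We do not know whether one holds for all
the operators \eqref{sos}. Our vector fields are linearly dependent and the
dimension is at least $9$. The results therefore do not exclude an algebraic
criterion in low dimension, or for linearly independent fields.

\end{document}
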